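\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\GL{\mathrm{GL}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Ext{\mathrm{Ext}}
\def\Aut{\mathrm{Aut}}
\def\diag{\mathrm{diag}}
\def\rk{\mathrm{rk}\,}
\def\tr{\mathrm{tr}}
\def\Tr{\mathrm{Tr}}
\def\av{\mathrm{av}}
\def\covol{\mathrm{covol}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\E{\mathcal{E}}
\def\M{\mathfrak{M}}
\def\m{\mathfrak{m}}
\def\eps{\varepsilon}


\begin{document}

\title{Counting crystallographic groups and flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the order of growth of the number of crystallographic
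groups, and of compact flat manifolds, in dimension $n$. Both numbers are
$2^{\Theta(n^2)}$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{MARIN}, Marin extends a construction of Gon\c calves, Guaschi and Ocampo
\cite{GGO} and attaches a crystallographic group to every complex reflection group
$W$. It is an extension of $W$ by the lattice of winding numbers around the
reflecting hyperplanes. A parity argument on these numbers excludes elements of order
$2$, so that the restriction of the extension to a $2$-subgroup of $W$ defines a
compact flat manifold.

We study a counting problem that these papers do not consider. Let
$s_n$ be the number of isomorphism classes of crystallographic groups of dimension
$n$, and $f_n \leq s_n$ the number of compact flat $n$-manifolds up to affine
equivalence. The finiteness of $s_n$ is Bieberbach's answer to the first part of
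Hilbert's 18th problem. Its values have been computed up to $n=6$ \cite{PLESCH}, but
its order of growth has remained unknown. Schwarzenberger obtained a lower bound
behaving like $2^{n^2}$ and conjectured that this is the true rate of growth (see
\cite{SCHWARZ} and the account in \cite{HILLER}). For manifolds, the real Bott
manifolds give a lower bound behaving like $2^{n^2/2}$ \cite{CMO}. The best published
upper bound we know of is Buser's $s_n \leq \exp\exp(4n^2)$ \cite{BUSER}.

We prove here that there is an absolute constant $c$ such that, for all $n$,
$$
2^{n^2 - O(n\log n)} \leq s_n \leq 2^{cn^2}
\qquad \mbox{and} \qquad
2^{\frac23 n^2 - O(n \log n)} \leq f_n \leq 2^{cn^2}.
$$
Thus $\log s_n$ and $\log f_n$ both have order \emph{exactly} $n^2$. The main new
point is the upper bound. It also gives the order of growth of the number of conjugacy
classes of finite subgroups of $\GL_n(\Z)$ and of $\GL_n(\Q)$.

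The lower bounds are obtained in section \ref{sect:main}. We let complex conjugation
act on a reflection arrangement, use a parity argument similar to Marin's, and count
the $2$-subgroups to which it applies. This recovers Schwarzenberger's bound and raises
the constant for manifolds from $1/2$ to $2/3$.

In section \ref{sect:ext} we turn to the upper bound. The Sylow subgroups of any
point group are $p$-subgroups of the reflection groups $G(p,1,m)$, and we bound the
number of extensions of the point group by counting their restrictions to these
subgroups. The prime $p$ contributes about $n^2 \log p/p^2$ to the logarithm of the
count, and the sum of these contributions converges. The point groups themselves are
counted in section \ref{sect:point}, following the strategy of Pyber's enumeration of
finite groups \cite{PYBER}. Section \ref{sect:kahler} deals with flat K\"ahler
manifolds.

We conclude with two remarks. First, our constant $c$ is much larger than $1$. We
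therefore confirm the order of growth predicted by Schwarzenberger, but we do \emph{not}
prove the finer statement $\log_2 s_n \sim n^2$. Second, the classification of finite
simple groups is used only in section \ref{sect:point}, through a theorem of Aschbacher
and Guralnick.

\section{Main construction}
\label{sect:main}

\subsection{Reminder on crystallographic groups}

We refer to \cite{CHARLAP} for the following facts. A crystallographic group of
dimension $n$ is an extension
$$
1 \to \Lambda \to \Gamma \to G \to 1
$$
in which $\Lambda \simeq \Z^n$ and $G$ is finite and acts faithfully on $\Lambda$.
One calls $G$ the point group. Such a $\Gamma$ is a discrete cocompact group of
isometries of $\R^n$, and every isomorphism between two of these groups is the
conjugation by an affine map. The torsion-free ones are the Bieberbach groups. They
classify compact flat manifolds up to affine equivalence, or equivalently up to
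diffeomorphism.

Let $G$ be a finite group and $V$ a finite-dimensional $\Q G$-module. A \emph{lattice}
in $V$ is a finitely generated $\Z G$-submodule which spans $V$. A \emph{pair} for
$(G,V)$ is a lattice $\Lambda$ together with a class $\alpha \in H^2(G,\Lambda)$. An
isomorphism of pairs is a $G$-isomorphism of lattices matching the two classes. We use
the same words over $\Z_p$ and $\Q_p$. Isomorphic pairs define isomorphic extensions,
hence
\begin{equation}\label{eq:sum}
s_n \leq \sum_G \# \{ \mbox{isomorphism classes of pairs for } (G,\Q^n) \},
\end{equation}
where $G$ runs over the conjugacy classes of finite subgroups of $\GL_n(\Q)$.

All the constants implied by $O(\cdot)$ are absolute. We often use that a group of
order $N$ has at most $N^{\log_2 N}$ subgroups, each of them being generated by at most
$\log_2 N$ elements.

\subsection{Winding numbers with signs}

The reflection group $W = \{\pm 1\}^n$ acts freely on the hyperplane complement
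$(\C^\times)^n$. Measuring paths by their winding numbers around the $n$ hyperplanes, we
identify the pure braid group with $P = \Z^n$ and the braid group with
$B = \frac12 \Z^n$. Complex conjugation in the $j$-th coordinate commutes with $W$ and
changes the sign of the $j$-th winding number. Adjoining these $n$ involutions to $B$,
we get the group $\widehat B$ of the isometries
$$
(b,\eps) : (x_j)_j \mapsto \left( (-1)^{\eps_j} x_j + b_j \right)_j,
\qquad b \in {\textstyle\frac12}\Z^n, \quad \eps \in \F_2^n,
$$
of $\R^n$. Setting $w = 2b \bmod 2$, the map $(b,\eps) \mapsto (w,\eps)$ is a
surjective morphism $\widehat B \to \F_2^n \times \F_2^n$ with kernel $P$. For a subgroup
$Q$ of $\F_2^n \times \F_2^n$ we let $\Gamma_Q$ be its preimage, which is a
crystallographic group of dimension $n$. We regard the $w_j$ and $\eps_j$ as linear
forms on $Q$.

The next lemma resembles the parity argument of \cite{MARIN}. It applies to a hyperplane
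as long as the sign of its winding number is preserved.

\begin{lemma}\label{lem:parity}
Assume that for every nonzero $(w,\eps) \in Q$ there exists $j$ with $w_j = 1$ and
$\eps_j = 0$. Then $\Gamma_Q$ is a Bieberbach group.
\end{lemma}
\begin{proof}
Let $\gamma = (b,\eps) \in \Gamma_Q \setminus P$, and choose $j$ as in the statement for
its image in $Q$. Then $\gamma^2 \in P$ has $j$-th winding number $2b_j$, which is odd.
Since $P$ is torsion-free, $\gamma$ has infinite order.
\end{proof}

We call $Q$ \emph{separated} if the forms $\eps_1,\dots,\eps_n$ are pairwise distinct
and span the dual of $Q$.

\begin{lemma}\label{lem:iso}
At most $2^n n!$ separated subgroups $Q$ give groups $\Gamma_Q$ of a given isomorphism
type.
\end{lemma}
\begin{proof}
If $Q$ is separated, the translation lattice of $\Gamma_Q$ is $\Z^n$, and the joint
eigenspaces of its point group are the coordinate axes. An isomorphism
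$\Gamma_Q \to \Gamma_{Q'}$ between two such groups is therefore the conjugation by a map
$x \mapsto Ax+t$, where $A$ is a signed permutation matrix. It sends $(b,\eps)$ to
$(b',\eps')$, where $\eps'$ is obtained by permuting $\eps$, and where $b'_j$ equals
$(Ab)_j$ if $\eps'_j = 0$ and $(Ab)_j + 2t_j$ otherwise. If the form $\eps'_j$ is nonzero
this forces $4t_j \in \Z$. Hence $Q'$ is determined by $Q$, the permutation, and the
parities of these integers.
\end{proof}

\subsection{Many Bieberbach groups from 2-subgroups}

\begin{theorem}\label{thm:lower}
We have $\log_2 s_n \geq n^2 - O(n \log n)$ and
$\log_2 f_n \geq \frac23 n^2 - O(n\log n)$.
\end{theorem}
\begin{proof}
The graphs of the $2^{n^2}$ linear maps $\eps \mapsto w$ are separated, so the first
bound follows from lemma \ref{lem:iso}.

For the second one, let $n \geq 6$ and $r = \lfloor 2n/3 \rfloor$. We define $Q$ as the
image of $\F_2^r$, with coordinates $a_1,\dots,a_r$, by choosing linear forms as follows.
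\begin{itemize}
\item For $j \leq r$ we take $w_j = a_j$. For $j > r$, the form $w_j$ is arbitrary.
\item We take $\eps_1 = 0$, and $\eps_j \in a_{j-1} + \langle a_1,\dots,a_{j-2} \rangle$
for $2 \leq j \leq r+1$.
\item For $j > r+1$, the form $\eps_j$ is any form distinct from the previous ones. There
are at least $2^r - n \geq 2^{r-1}$ choices for it.
\end{itemize}
These subgroups are separated and pairwise distinct. The base $2$ logarithm of their
number is at least
$$
r(n-r) + \binom r2 + (r-1)(n-r-1) = \frac23 n^2 - O(n).
$$
If $a \neq 0$ and $j$ is the least index with $a_j = 1$, then $w_j(a) = 1$ and
$\eps_j(a) = 0$. So lemma \ref{lem:parity} applies to all of them, and we conclude by
lemma \ref{lem:iso}.
\end{proof}

The triangular shape of the first $r$ coordinates is the one of real Bott manifolds
\cite{CMO}. The gain comes from the remaining coordinates, on which the parity argument
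imposes no condition.

\section{Possible extensions of a given point group}
\label{sect:ext}

In this section $G$ is a finite subgroup of $\GL(V)$, with $V = \Q^n$. We set
$$
\kappa_p = \frac{\log p}{(p-1)^2}.
$$
The sums over primes will be controlled by the following two estimates, the second of
which is Chebyshev's:
\begin{equation}\label{eq:primes}
\sum_p \kappa_p < \infty, \qquad \sum_{p \leq n+1} \log (2n) = O(n).
\end{equation}

\subsection{Sylow subgroups and denominators}

Let $m = \lfloor n/(p-1) \rfloor$. The reflection group
$G(p,1,m) = \mu_p \wr \mathfrak{S}_m$ acts on $\Q(\zeta_p)^m$, and so embeds in
$\GL_n(\Q)$. Every finite $p$-subgroup $S$ of $\GL_n(\Q)$ is conjugate to a subgroup of
it (see \cite{SERRE}, theorems 1 and $1'$). In particular, the primes dividing $|G|$ are
at most $n+1$. The $p$-adic valuation of $m!$ is at most $m/(p-1)$. Intersecting $S$ with
$\mu_p^m$, we thus get an elementary abelian subgroup $E \leq S$ with
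\begin{equation}\label{eq:sylow}
\log [S:E] \leq \kappa_p n, \qquad |S| \leq p^{2n/(p-1)}.
\end{equation}

For a finite group $H$, we write $\av_H = |H|^{-1}\sum_{h \in H} h$. We let $G$ act on
$\End_\Q(V)$ by conjugation. The lemma below is obvious for $d = |G|$, but $\log |G|$ can
be of order $n \log n$, which would be too large for us.

\begin{lemma}\label{lem:denom}
There is an integer $d \geq 1$ with $\log d = O(n)$ such that, for every lattice
$\Lambda$ in $V$,
$$
d \cdot H^2(G,\Lambda) = 0 \qquad \mbox{and} \qquad
d \cdot \av_G (\End_\Z \Lambda) \subset \End_G(\Lambda).
$$
\end{lemma}
\begin{proof}
Let $p$ divide $|G|$, let $S$ be a Sylow $p$-subgroup of $G$, and let $E \leq S$ be as
above. At most $n$ complex characters of $E$ occur in $V$. Two distinct characters agree
on a proportion $1/p$ of $E$. So, given any family of pairs of distinct characters, some
element of $E$ separates all but a proportion at most $1/p$ of these pairs. Repeating
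this, we find a subgroup $E' \leq E$ of order at most $pn^2$ on which the characters
occurring in $V$ remain distinct. We set
$$
d = \prod_{p \mid |G|} p\,[S:E]\,|E'|.
$$
Then $\log d = O(n)$ by (\ref{eq:primes}) and (\ref{eq:sylow}). The two properties can be
checked one prime at a time, and are clear at the primes not dividing $|G|$.

The groups $E$ and $E'$ have the same fixed vectors in $\End_\Q(V)$. On this space we
therefore have
$$
\av_G = \frac1{[G:E]} \sum_{g \in G/E} g \circ \av_{E'}.
$$
The $p$-part of the denominator divides $[S:E]\,|E'|$, which gives the second property.

The groups $E$ and $E'$ also have the same isotypic components $V_\theta$ in $V$. Hence
multiplication by $|E'|$ on $\Lambda$ factors, as an $E$-morphism, through
$\bigoplus_\theta \Lambda \cap V_\theta$. Each $H^2(E,\Lambda \cap V_\theta)$ is killed
by $p$. For trivial $\theta$, this is because $H^2(E,\Z) = \Hom(E,\Q/\Z)$. Otherwise some
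$z \in E$ satisfies $1+z+\dots+z^{p-1} = 0$ on $V_\theta$, while $z$ acts trivially in
cohomology. Thus $p|E'|$ kills $H^2(E,\Lambda)$. The first property follows, because
restriction to $E$ followed by corestriction is multiplication by $[G:E]$.
\end{proof}

\subsection{Lattices for $p$-groups}

Here $S$ is any finite $p$-group, and modules and lattices are taken over $\Q_p$ and
$\Z_p$. We let $\nu(S,U)$ be the number of isomorphism classes of lattices in a module
$U$. We start with two observations.

Let $L$ be a lattice in a nontrivial irreducible module of dimension $m$. Choose
$z \in S$ whose image is central of order $p$ in the image of $S$. It fixes no nonzero
vector, so it makes $L$ into a module over $\Z_p[\zeta_p]$. Hence
\begin{equation}\label{eq:z}
L \simeq \Z_p[\zeta_p]^{m/(p-1)}, \qquad |L/(1-z)L| = p^{m/(p-1)}.
\end{equation}

Any subgroup $H \leq S$ starts a chain $H = H_0 < H_1 < \dots < H_k = S$ in which each
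term is normal of index $p$ in the next one. For every $S$-module $M$, the
inflation-restriction sequences give
\begin{equation}\label{eq:chain}
|H^1(S,M)| \leq |H^1(H,M)| \prod_{i<k} |H^1(H_{i+1}/H_i, M^{H_i})|.
\end{equation}

\begin{lemma}\label{lem:ext}
Let $L,L'$ be lattices in nontrivial irreducible modules of dimensions $m,m'$. Then
$\log |\Ext^1_S(L,L')| \leq \kappa_p mm'$.
\end{lemma}
\begin{proof}
We have $\Ext^1_S(L,L') = H^1(S,M)$ with $M = \Hom_{\Z_p}(L,L')$. As $M$ is torsion-free,
this group does not change when $S$ is replaced by its image in $\GL(L \oplus L')$. So we
assume $S$ faithful, and take $z \in S$ central of order $p$. On each of $L$ and $L'$, it
acts either trivially or without nonzero fixed vector.

Suppose that $z$ is nontrivial on both. An extension of $L$ by $L'$ as
$\langle z \rangle$-modules is then a $\Z_p[\zeta_p]$-module, so it splits. Thus
$H^1(\langle z \rangle, M) = 0$. Also $\rk M^z = mm'/(p-1)$. If a cyclic group
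$\langle \sigma \rangle$ of order $p$ acts on a lattice $N$, and $N_0$ is the kernel of the
norm map, then $H^1(\langle\sigma\rangle,N)$ is a quotient of $N_0/(1-\sigma)N_0$. The
latter has order $p^{(\rk N - \rk N^\sigma)/(p-1)}$. Apply (\ref{eq:chain}) with
$H = \langle z \rangle$. The exponents telescope, and we get
$|H^1(S,M)| \leq p^{mm'/(p-1)^2}$.

Otherwise, exchanging $(L,L')$ with the duals $(L'^*,L^*)$ if needed, $z$ is trivial on
$L$ and nontrivial on $L'$. Then $M^z = 0$, so $H^1(S,M)$ embeds in
$$
H^1(\langle z \rangle,M)^S = \Hom_S(L, L'/(1-z)L').
$$
By (\ref{eq:z}), the $S$-module $L$ is generated by $m/(p-1)$ elements and
$L'/(1-z)L'$ has order $p^{m'/(p-1)}$. This gives the same bound.
\end{proof}

Let $U = U_1 \oplus \dots \oplus U_k$, with $U_i$ nontrivial irreducible of dimension
$m_i$. A lattice in $U$ is an iterated extension of lattices in the $U_i$, so the lemma
implies
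\begin{equation}\label{eq:triang}
\log \nu(S,U) \leq \sum_i \log \nu(S,U_i) + \kappa_p \sum_{i<j} m_i m_j.
\end{equation}

The next lemma is a relative form of Maranda's averaging argument.

\begin{lemma}\label{lem:index}
If $H \leq S$ has index $p$, then $\nu(S,U) \leq \nu(H,U)\, p^{2 \dim \End_H(U)}$.
\end{lemma}
\begin{proof}
Fix an $H$-lattice $L$ and $g \in S \setminus H$, and set $\E = \End_H(L)$. An extension to
$S$ of the action on $L$ is determined by the image $\gamma$ of $g$. Two such images
$\gamma,\gamma'$ normalize $\E$, and satisfy $\gamma'\gamma^{-1} \in \E^\times$ and
$\gamma'^p = \gamma^p$. If $\gamma'\gamma^{-1} \in 1 + p^2\E$, then
$\gamma'^i\gamma^{-i} \in 1+p^2\E$ for all $i$. The element
$$
\phi = \frac1p \sum_{i=0}^{p-1} \gamma'^i \gamma^{-i} \in 1 + p\E
$$
is then invertible and satisfies $\gamma'\phi = \phi\gamma$. So there are at most
$|\E/p^2\E|$ extensions up to isomorphism.
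\end{proof}

\begin{proposition}\label{prop:lattices}
If $U$ has dimension $m \geq 1$ and $U^S = 0$, then
$$
\log \nu(S,U) \leq \tfrac12 \kappa_p m^2 + 4m \log(2m).
$$
\end{proposition}
\begin{proof}
We argue by induction on $m$. By (\ref{eq:triang}) we can assume that $U$ is irreducible,
and we can also assume that it is faithful. Then $S$ has cyclic center. Either $S$ has a
normal subgroup $A \simeq (\Z/p)^2$, or $S$ is cyclic, or $p=2$ and $S$ has a cyclic
subgroup of index $2$ (\cite{GOR}, theorem 5.4.10).

If $S$ is cyclic, the lattices are free modules over the discrete valuation ring
$\Z_p[\zeta_{|S|}]$, and $\nu(S,U) = 1$.

Suppose that $p=2$ and that $H$ is a nontrivial cyclic subgroup of index $2$. By
Clifford's theorem, the restriction of $U$ to $H$ consists of one or two copies of
$\Q_2(\zeta_{|H|})$. Hence $\nu(H,U) = 1$ and $\dim \End_H(U) \leq 2m$. Lemma
\ref{lem:index} gives $\log \nu(S,U) \leq 4m\log 2$.

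In the remaining case, the centralizer $H$ of $A$ has index $p$. As $A$ is faithful and
not cyclic, $U$ is not $A$-isotypic. So it has $p$ isotypic components $U_i$ under $A$,
which are permuted transitively by $S/H$. They are nontrivial, pairwise non-isomorphic,
irreducible $H$-modules of dimension $m/p$. Since $U_i$ is a vector space over the
division algebra $\End_H(U_i)$, we have $\dim \End_H(U) \leq m$. Lemma \ref{lem:index},
inequality (\ref{eq:triang}) and the induction hypothesis give
$$
\log \nu(S,U) \leq 2m\log p + \frac{\kappa_p m^2}{2p} + 4m \log\frac{2m}p
+ \kappa_p \binom p2 \frac{m^2}{p^2}
\leq \frac12 \kappa_p m^2 + 4m\log(2m). \qedhere
$$
\end{proof}

\subsection{Extensions of $p$-groups}

We write $V_p = V \otimes \Q_p$.

\begin{proposition}\label{prop:ppairs}
Let $S$ be a $p$-subgroup of $G$. The logarithm of the number of isomorphism classes of
pairs for $(S,V_p)$ is at most $12\kappa_p n^2 + 4n\log(2n)$.
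\end{proposition}
\begin{proof}
Write $V_p = V_p^S \oplus U$. A pair $(L,\alpha)$ has an image $(L',\alpha')$, with
$L' = L/L^S$, which is a pair for $(S,U)$. Proposition \ref{prop:lattices} bounds the
number of choices for $L'$.

We next count the choices for $\alpha'$. The lattice $L'$ is an iterated extension of
lattices $L_i$ in nontrivial irreducible modules $U_i$ of dimensions $m_i$. We have
$H^2(S,L_i) = H^1(S,T_i)$, with $T_i = U_i/L_i$. Choose $z$ as in (\ref{eq:z}) for $L_i$.
Then $1-z$ is onto on $T_i$, so $H^1(\langle z \rangle, T_i) = 0$, and
$|T_i^z| = p^{m_i/(p-1)}$. In (\ref{eq:chain}) for $H = \langle z \rangle$ there are at most
$\log_p |S|$ further factors, each bounded by $|T_i^z|$. Using (\ref{eq:sylow}) we get
$$
\log |H^2(S,L')| \leq \frac n{p-1} \log |S| \leq 2\kappa_p n^2.
$$

Finally we fix $(L',\alpha')$, with corresponding extension $\Gamma'$, and count the pairs
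$(L,\alpha)$ above it. The extension $\Gamma$ defined by $(L,\alpha)$ embeds in
$V_p \rtimes S$, because $H^2(S,V_p) = 0$. Projecting along $U \rtimes S$ gives a morphism
$\Gamma \to V_p^S$ which is the identity on $L^S$. It induces a morphism
$\tau : \Gamma' \to V_p^S/L^S$, and $\Gamma$ is the fiber product of $\Gamma'$ and $V_p^S$
over $V_p^S/L^S$. Choosing a basis of $L^S \simeq \Z_p^a$, we view $\tau$ as an element of
$X^a$, where $X = \Hom(\Gamma',\Q_p/\Z_p)$. So the isomorphism class of $(L,\alpha)$ is
determined by the orbit of $\tau$ under $\GL_a(\Z_p)$.

By (\ref{eq:z}), the coinvariants of $S$ on $L'$ have order at most $p^{n/(p-1)}$. With
(\ref{eq:sylow}), this gives $|X| \leq p^{3n/(p-1)}$. Two surjections from $\Z_p^a$ to the
same finite module differ by an element of $\GL_a(\Z_p)$. Hence the orbit of $\tau$
depends only on the subgroup of $X$ generated by its entries. The $p$-group $X$ has at
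most $p^{(\log_p|X|)^2} \leq \exp(9\kappa_p n^2)$ subgroups. Adding the three
contributions proves the claim.
\end{proof}

\subsection{From the Sylow subgroups to the point group}

We use Higman's remark that a lattice is a direct summand of the module induced from its
restriction to a Sylow subgroup.

\begin{proposition}\label{prop:local}
The logarithm of the number of isomorphism classes of pairs for $(G,V_p)$ is at most
$12\kappa_p n^2 + O(n\log(2n))$. It is $0$ if $p$ does not divide $|G|$.
\end{proposition}
\begin{proof}
If $p$ does not divide $|G|$, then $H^2$ vanishes, and the lattices are projective, hence
determined by $V_p$. In general, let $S$ be a Sylow $p$-subgroup. By proposition
\ref{prop:ppairs}, it is enough to show that at most $(n^2+1)^n$ classes of pairs
$(L,\alpha)$ for $G$ have a given restriction to $S$.

This restriction determines the isomorphism class of $I = \Hom_S(\Z_pG,L)$. As $[G:S]$ is
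prime to $p$, the natural $G$-morphism $\eta : L \to I$ has a retraction $\rho$. Fix a
decomposition of $I$ into indecomposable lattices $I_j$. By the Krull--Schmidt theorem,
$L$ is isomorphic to a sum of at most $n$ of them, and each of these satisfies
$\Hom_G(I_j,V_p) \neq 0$. The number of indices $j$ with this property is at most
$$
\dim \Hom_G(I,V_p) = \dim \End_S(V_p) \leq n^2.
$$
This leaves at most $(n^2+1)^n$ isomorphism classes for $L$.

It remains to see that $(L,\alpha)$ and $(L,\alpha')$ are isomorphic whenever their
restrictions are. Shapiro's isomorphism $H^2(G,I) \simeq H^2(S,L)$ sends $\eta\alpha$ to
the restriction of $\alpha$. An isomorphism between the restrictions thus induces a
$G$-automorphism $h$ of $I$ with $h\eta\alpha = \eta\alpha'$. The element $f = \rho h \eta$
of $\E = \End_G(L)$ satisfies $f\alpha = \alpha'$. Symmetrically, $f'\alpha' = \alpha$ for
some $f' \in \E$. If $\mathfrak a$ is the left ideal annihilating $\alpha$, then
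$1-f'f \in \mathfrak a$, so $\E f + \mathfrak a = \E$. In a semilocal ring such as $\E$,
this implies that $f + \mathfrak a$ contains a unit (\cite{BASS}, lemma 6.4). This unit
sends $\alpha$ to $\alpha'$.
\end{proof}

\subsection{The size of a genus}

Two pairs for $(G,V)$ are in the same \emph{genus} if their completions at every prime are
isomorphic. We write $\hat Y = Y \otimes \hat\Z$. We use the following standard facts
\cite{REINER}: the maximal orders of a simple $\Q$-algebra are conjugate at every prime,
and their one-sided ideals are locally principal.

\begin{lemma}\label{lem:class}
Let $D$ be a division algebra of dimension $\delta$ over $\Q$ and $\m$ a maximal order of
$D$. Let $\Delta$ be the absolute value of its discriminant for the trace $\Tr$ of the
regular representation. Then
$|D^\times \backslash \hat D^\times / \hat\m^\times| \leq 2^\delta \Delta$.
\end{lemma}
\begin{proof}
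The left-hand side is the number of classes of right ideals of $\m$. Write $D \otimes \R$
as a product of matrix algebras, let $x^*$ be the conjugate transpose, and set
$|x|^2 = \Tr(xx^*)$. Then $\covol(\m) = \sqrt\Delta$. Moreover $|x|$ is the Hilbert--Schmidt
norm of the multiplication by $x$, whose determinant $N(x)$ therefore satisfies
$|N(x)| \leq (|x|^2/\delta)^{\delta/2}$.

Let $J$ be a nonzero right ideal. By Minkowski's convex body theorem, $J^{-1}$ contains
some $x \neq 0$ with $|x|^2 \leq \delta\,\covol(J^{-1})^{2/\delta}$, and so
$|N(x)| \leq \covol(J^{-1})$. The right ideal $xJ \subset \m$ lies in the class of $J$ and
has index $[J^{-1} : \m x] \leq \sqrt\Delta$. The number of classes is thus at most
$\Delta\,\zeta_\m(2)$, where $\zeta_\m(s) = \sum_{J \subset \m} [\m:J]^{-s}$.

Let $F$ be the center of $D$ and $t^2 = \dim_F D$. By Hey's formula (see \cite{BUSHREI}),
$\zeta_\m(s)$ is the product $\prod_{j=0}^{t-1} \zeta_F(ts-j)$ with finitely many Euler
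factors removed. Hence $\zeta_\m(2) \leq \zeta_F(2)^t \leq \zeta(2)^\delta \leq 2^\delta$.
\end{proof}

\begin{proposition}\label{prop:genus}
A genus contains at most $(2d^3)^n$ isomorphism classes of pairs, where $d$ is the integer
of lemma \ref{lem:denom}.
\end{proposition}
\begin{proof}
Let $(\Lambda,\alpha)$ be a pair, $A = \End_G(V)$ and $\E = \End_G(\Lambda)$. The group
$\hat A^\times$ acts on the set of pairs. Its orbits are the genera, and the orbits of
$A^\times$ are the isomorphism classes. So we must bound
$|A^\times \backslash \hat A^\times / \mathcal U|$, where $\mathcal U$ is the stabilizer of
$(\Lambda,\alpha)$.

For an order $\mathcal O$ of $A$, let $\mathcal O^\#$ be its dual for the form
$\tr_V(xy)$. The lattice $\End_\Z \Lambda$ is self-dual for this form, and $\E$ is a direct
summand of it as an abelian group. Every linear form $\E \to \Z$ can thus be written
$\tr_V(\phi\,\cdot) = \tr_V(\av_G(\phi)\,\cdot)$ with $\phi \in \End_\Z\Lambda$. By lemma
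\ref{lem:denom} we get $d\,\E^\# \subset \E$. If $\M \supset \E$ is a maximal order, then
$\M \subset \M^\# \subset \E^\#$, so that
\begin{equation}\label{eq:cond}
d\,\M \subset d\,\M^\# \subset \E \subset \M.
\end{equation}
Since $d\alpha = 0$, it follows that $\mathcal U$ contains
$\mathcal U_0 = \hat\M^\times \cap (1 + d^2\hat\M)$.

The set $A^\times \backslash \hat A^\times / \mathcal U_0$ is a product over the simple
factors $M_k(D)$ of $A$. The dimensions $\delta = \dim_\Q D$ add up to at most $n$, because
each $D$ is, up to opposition, the commutant of a different irreducible constituent of $V$.
So it suffices to bound the contribution of one factor by $(2d^3)^\delta$.

The number of double cosets is unchanged when $\mathcal U_0$ is conjugated in
$\hat A^\times$. We can therefore assume that the corresponding factor of $\M$ is $M_k(\m)$,
with $\m$ a maximal order of $D$. The inclusion $d\,\M^\# \subset \M$ is a local condition
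and is preserved by this conjugation. On the matrices $\diag(x,0,\dots,0)$, the form
$\tr_V$ is a positive integer multiple of $\Tr(x)$. Hence $d$ multiplies the $\Tr$-dual of
$\m$ into $\m$, and $\Delta \leq d^\delta$.

Every coset of $\mathcal U_0$ in $\GL_k(\hat D)$ contains an element which is trivial at
almost all primes. Since each $D \otimes \Q_p$ is semisimple, this element can be written
$uy$, where $u$ is a product of elementary matrices over $\hat D$ and
$y = \diag(x,1,\dots,1)$ with $x \in \hat D^\times$. As $D$ is dense in $\hat D$, there is
$u_0 \in \GL_k(D)$ with $u_0^{-1}u \in y\,\mathcal U_0\,y^{-1}$. Thus every double coset
contains such a $y$. Their number is at most
$$
\left| D^\times \backslash \hat D^\times / \big(\hat\m^\times \cap (1+d^2\hat\m)\big) \right|
\leq 2^\delta \Delta \cdot |\m/d^2\m| \leq (2d^3)^\delta
$$
by lemma \ref{lem:class}.
\end{proof}

\begin{theorem}\label{thm:pairs}
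For every finite subgroup $G$ of $\GL_n(\Q)$, there are at most $\exp O(n^2)$ isomorphism
classes of pairs for $(G,\Q^n)$.
\end{theorem}
\begin{proof}
By proposition \ref{prop:local} and (\ref{eq:primes}), the logarithm of the number of genera
is at most
$$
\sum_{p \leq n+1} \left( 12\kappa_p n^2 + O(n\log(2n)) \right) = O(n^2).
$$
By proposition \ref{prop:genus} and lemma \ref{lem:denom}, each genus contains at most
$\exp O(n^2)$ classes.
\end{proof}

\section{Possible point groups}
\label{sect:point}

\subsection{Solvable groups}

An irreducible subgroup of $\GL_b(\Q)$ is called primitive if it permutes the summands of no
nontrivial direct sum decomposition of $\Q^b$. The following lemma is a consequence of the
classical structure theory of such groups.

\begin{lemma}\label{lem:prim}
A finite primitive solvable subgroup $H$ of $\GL_b(\Q)$ satisfies
$\log|H| = O(\log^2(2b))$. There are at most $\exp O(b^2)$ conjugacy classes of such
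subgroups.
\end{lemma}
\begin{proof}
A normal subgroup of $H$ acts isotypically, so the abelian ones are cyclic. Let $F$ be the
Fitting subgroup of $H$. The characteristic abelian subgroups of its Sylow subgroups are
cyclic. By a theorem of P. Hall (\cite{GOR}, theorem 5.4.9), each of these Sylow subgroups
is a central product of two groups. The first is trivial or extraspecial, and the second is
cyclic, or is a dihedral, semidihedral or quaternion $2$-group. Hence $F$ has a subgroup
$F_0$ of index at most $2$, with cyclic center $Z \supset Z(F)$, such that $F_0/Z$ is
abelian.

The subgroups of prime order of $Z$ lie in $Z(F)$. They are thus normal in $H$ and fix no
nonzero vector. So every irreducible constituent of $\C^b$ under $F_0$ is faithful on $Z$.
Its character then vanishes outside $Z$, and its degree is $[F_0:Z]^{1/2}$. By rationality,
all the $\varphi(|Z|)$ faithful characters of $Z$ occur. Since $\varphi(a)^2 \geq a/2$, we
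get
$$
b^2 \geq \varphi(|Z|)^2\,[F_0:Z] \geq |F|/4.
$$
As $H$ is solvable, $F$ contains its centralizer. Therefore
$|H| \leq |F|\,|\Aut F| \leq |F|^{1+\log_2|F|}$, which is the first claim.

A solvable group of order at most $N$ has a polycyclic presentation with at most $\log_2 N$
generators and $O(\log^2 N)$ relations, each of which is given by an element of the group.
So there are at most $\exp O(\log^3 N)$ such groups. Each of them has at most $N$
irreducible rational representations. This gives at most $\exp O(\log^6(2b))$ classes.
\end{proof}

\begin{proposition}\label{prop:solv}
The finite solvable subgroups of $\GL_n(\Q)$ have order at most $\exp O(n)$, and form at
most $\exp O(n^2)$ conjugacy classes.
\end{proposition}
\begin{proof}
Let $K$ be such a subgroup. Decompose $\Q^n$ into irreducible modules, and write each of
them as induced from a primitive one. This conjugates $K$ into a group
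$\prod_i H_i \wr T_i$, where $H_i \leq \GL_{b_i}(\Q)$ is primitive and solvable,
$T_i \leq \mathfrak S_{m_i}$ is solvable, and $\sum b_i m_i = n$.

A solvable subgroup of $\mathfrak S_m$ has order at most $24^{(m-1)/3}$ \cite{DIXON}, and
$\mathfrak S_m$ has at most $\exp O(m^2)$ subgroups \cite{PYBER}. There are at most $4^n$
sequences $(b_i,m_i)$. By lemma \ref{lem:prim}, there are thus at most $\exp O(n^2)$ groups
$\prod_i H_i \wr T_i$ up to conjugacy, each of order at most $\exp O(n)$. Each of them
therefore has at most $\exp O(n^2)$ subgroups.
\end{proof}

\subsection{The general case}

We use two classical theorems. By Minkowski's lemma, reduction modulo $3$ is injective on
the finite subgroups of $\GL_n(\Z)$ (see \cite{SERRE}). By a theorem of Aschbacher and
Guralnick \cite{ASCHGUR}, every finite group is generated by two solvable subgroups.

\begin{proposition}\label{prop:point}
The group $\GL_n(\Q)$ has at most $\exp O(n^2)$ conjugacy classes of finite subgroups.
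\end{proposition}
\begin{proof}
Let $a(n)$ be the number of subgroups of $\GL_n(\F_3)$ which are reductions of finite
solvable subgroups $K$ of $\GL_n(\Z)$. Up to conjugacy, such a reduction is determined by the
class of $K$ in $\GL_n(\Q)$ and by the isomorphism class of the $K$-lattice $\Z_3^n$. Since
$|\GL_n(\F_3)| \leq 3^{n^2}$, propositions \ref{prop:solv} and \ref{prop:local} give
$a(n) \leq \exp O(n^2)$.

A finite subgroup $G$ of $\GL_n(\Q)$ preserves a lattice, so it embeds in $\GL_n(\F_3)$. It
follows that $|G| \leq 3^{n^2}$, that $G$ has at most $a(n)$ solvable subgroups, and that
there are at most $a(n)^2$ possibilities for its isomorphism type. A group $G$ has at most
$|G|$ irreducible rational representations. So the \emph{irreducible} finite subgroups of
$\GL_n(\Q)$ form at most $3^{n^2}a(n)^2$ conjugacy classes.

An arbitrary $G$ is conjugate into a product $\prod_i G_i$, where $G_i \leq \GL_{n_i}(\Q)$ is
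finite and irreducible and $\sum n_i = n$. By what precedes, there are at most $\exp O(n^2)$
such products up to conjugacy. Fix one of them. Each of its solvable subgroups lies in the
product $\prod_i K_i$ of its projections. There are at most $\prod_i a(n_i)$ choices for the
$K_i$. By proposition \ref{prop:solv}, $\prod_i K_i$ has order at most $\exp O(n)$, and so it
has at most $\exp O(n^2)$ subgroups. Thus $\prod_i G_i$ has at most $\exp O(n^2)$ solvable
subgroups, and $G$ is generated by two of them.
\end{proof}

\begin{theorem}\label{thm:upper}
There is an absolute constant $c$ such that $s_n \leq 2^{cn^2}$ for all $n \geq 1$.
\end{theorem}
\begin{proof}
Combine (\ref{eq:sum}), theorem \ref{thm:pairs} and proposition \ref{prop:point}.
\end{proof}

\begin{corollary}
Each of the following numbers is $2^{\Theta(n^2)}$:
\begin{enumerate}
\item the number of crystallographic groups of dimension $n$;
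\item the number of compact flat $n$-manifolds;
\item the number of conjugacy classes of finite subgroups of $\GL_n(\Z)$;
\item the number of conjugacy classes of finite subgroups of $\GL_n(\Q)$.
\end{enumerate}
\end{corollary}
\begin{proof}
All of them are at most $s_n$; for the last two, consider the groups $\Z^n \rtimes G$. The
first two lower bounds are theorem \ref{thm:lower}. For the others, $\{\pm1\}^n$ has at least
$2^{\lfloor n^2/4 \rfloor}$ subgroups, and two of them are conjugate in $\GL_n(\Q)$ only if
they differ by a permutation of the coordinates.
\end{proof}

\section{K\"ahler manifolds}
\label{sect:kahler}

Marin observes in \cite{MARIN} that some of his manifolds are K\"ahler. In our setting, this
can always be achieved by doubling the dimension.

\begin{corollary}
The number of diffeomorphism types of compact flat K\"ahler manifolds of complex dimension
$n$ lies between $2^{\frac23 n^2 - O(n\log n)}$ and $2^{4cn^2}$.
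\end{corollary}
\begin{proof}
The upper bound is theorem \ref{thm:upper} in dimension $2n$. For the lower bound, let $Q$ be
one of the subgroups built in the second part of the proof of theorem \ref{thm:lower}.
Consider the group of the holomorphic isometries
$$
(z_j)_j \mapsto \left( (-1)^{\eps_j} z_j + b_j + \mathrm{i}\, b'_j \right)_j,
\qquad (b,\eps) \in \Gamma_Q, \quad b' \in \Z^n,
$$
of $\C^n$. It is discrete and cocompact. Being an extension of $\Gamma_Q$ by $\Z^n$, it is
torsion-free, so it defines a flat K\"ahler manifold.

Its translation lattice is $\Z[\mathrm{i}]^n$, and the joint eigenspaces of its point group
are the $n$ complex axes. An isomorphism between two such groups thus permutes these axes, and
its linear part acts on each of them by an element of $\GL_2(\Z)$. As in lemma \ref{lem:iso},
the target is determined by the permutation, by these $n$ matrices modulo $2$, and by $2n$
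parities coming from the translation part. So an isomorphism type occurs at most $24^n n!$
times, and the count of theorem \ref{thm:lower} concludes the proof.
\end{proof}

\end{document}
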